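\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\wt}{\mathrm{wt}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
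\DeclareMathOperator{\dist}{dist}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\newcommand{\sss}{\par\medskip\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\begin{document}
\title{The non-archimedean SYZ fibration in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a maximally degenerate Calabi-Yau variety of any dimension with a minimal model that has strict normal crossings along its two-dimensional strata. We show that it carries a non-archimedean SYZ fibration whose singularities in codimension two are all of focus-focus type, and we determine their number and monodromy. Such a fibration does not always exist: we give counterexamples that are Zariski dense in a complete family of Calabi-Yau threefolds. None of them acquires a Kulikov model after base change. The main tool is a linearization of minimal models around exceptional curves in their two-dimensional strata.
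\end{abstract}

\maketitle

\section{Introduction}
\sss The conjecture of Strominger, Yau and Zaslow \cite{SYZ} says that a Calabi-Yau manifold close to a maximal degeneration is fibered in tori, and that its mirror comes from the dual fibration. The singular fibers are an essential part of this picture. They create the monodromy, and they are the source of the holomorphic discs that correct the complex structure of the mirror. The wall-crossing constructions of Kontsevich--Soibelman \cite{KoSo} and Gross--Siebert \cite{GS} therefore start from precise assumptions on the singularities. In codimension two, the expected singularity is the {\em focus-focus} singularity, with equation $uv=1+z$; see also \cite{Gro}.

\sss Kontsevich and Soibelman proposed to realize the fibration as a retraction of a Berkovich space onto its essential skeleton. Nicaise, Xu and Yu constructed such retractions from minimal dlt-models, and proved that they are affinoid torus fibrations outside the faces of codimension two \cite{NXY}. Non-archimedean geometry has since led to special Lagrangian fibrations on regions of almost full volume, through the work of Blum--Liu \cite{BL} and Li \cite{Li}. These results concern the smooth fibers. Along a face of codimension two, the retraction of \cite{NXY} need not even have unipotent monodromy.

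\sss Better retractions are known in several cases. For surfaces, a singular point can be split into focus-focus points by ``moving worms'' \cite{KoSo,GHK}, the tropical form of the elementary modifications in \cite{FM}. In higher dimensions, Mazzon and Pille-Schneider treated the quintic threefold and proved that toric strata give smooth points of the fibration \cite{MPS}. Pille-Schneider \cite{PS} and Yamamoto \cite{Ya} treated hypersurfaces and complete intersections in toric varieties. These higher-dimensional constructions start from a degeneration into a union of toric varieties.

\sss In this paper we ask whether every maximally degenerate Calabi-Yau variety has an SYZ fibration with only focus-focus singularities in codimension two. We prove that this is so, in every dimension, if the variety has a Kulikov model, and more generally if some minimal model is snc along its two-dimensional strata (Theorem \ref{thm:main}). No toric degeneration is needed, and there is no condition on the strata of higher dimension. In general, the answer is no. We exhibit Calabi-Yau threefolds with fundamental group $\Z/2$, Zariski dense in their moduli space, for which no continuous retraction onto the skeleton has this property (Theorem \ref{thm:counter}). Thus the theorem of \cite{NXY} that minimal models are snc along one-dimensional strata does not extend to dimension two, even if we may choose a general degeneration, a base change and the model (Corollary \ref{cor:kulikov}).

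This falls short of a complete description of the singular fibers. We prove nothing about the fibers in codimension three and higher, and we do not know whether the hypothesis on the model can be dropped for simply connected varieties.

\subsection*{Preliminaries and notation}
\sss Let $k$ be an algebraically closed field of characteristic zero, $R=k[[t]]$ and $K=k((t))$. We write $\val=-\ln|\cdot|$, normalized by $\val t=1$. A formal $R$-scheme $\fY$ that is formally of finite type has a generic fiber $\fY_\eta$, a $K$-analytic space with a specialization map to $\fY$ \cite{Be96}. The inverse image of a subset $Z$ is its {\em tube} $\tube{Z}$. If $Z$ is closed, then $\tube{Z}$ is open, and it is the generic fiber of the completion along $Z$. A coherent ideal $\mathcal I$ defines a continuous function $\val\mathcal I\colon\fY_\eta\to[0,\infty]$, the minimum of the valuations of local generators.

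\sss \label{sss:models} We use the terminology of \cite{NXY}. A Calabi-Yau variety $X$ over $K$ is smooth, geometrically connected, has trivial canonical bundle, and will always be projective. We set $n=\dim X$. It is {\em maximally degenerate} if it has a semistable snc-model and its essential skeleton $\Sk(X)\subset X^{\an}$ has dimension $n$. In that case $\Sk(X)$ is purely of dimension $n$ \cite[4.2.4]{NiXu}.

By a {\em minimal model} we mean a good minimal dlt-model with reduced special fiber. This is a normal proper flat model $\cX$ over $R$ such that $\cX_k$ is reduced with $\Q$-Cartier components, $(\cX,\cX_k)$ is dlt, and $K_{\cX/R}\sim0$. It is {\em snc along} a subset if, near that subset, $\cX$ is regular and $\cX_k$ has strict normal crossings. It is a {\em Kulikov model} if it is snc everywhere. The dual complex of $\cX_k$ is identified with $\Sk(X)$, and the valuations of local equations of the components define a retraction $\rho_{\cX}\colon X^{\an}\to\Sk(X)$ \cite[(2.4)]{NXY}.

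An {\em affinoid torus fibration} is a map that is, locally on the base, isomorphic to a restriction of the tropicalization $\val\colon\Gm^{n,\an}\to\R^n$ over an open subset of $\R^n$. If $X$ is maximally degenerate, then $\rho_{\cX}$ is an affinoid torus fibration outside the faces of codimension $\geq2$ \cite[6.1]{NXY}.

\sss \label{sss:looijenga} A {\em Looijenga pair} $(S,D)$ is a smooth projective rational surface $S$ with an anticanonical cycle $D$ of smooth rational curves. After blowing up nodes of $D$, every Looijenga pair arises from a toric pair by blowing up smooth points of the boundary and taking strict transforms \cite[1.3]{GHK}. The number of the latter blow-ups is the {\em charge} $Q(S,D)=\chi(S\setminus D)$.

\section{Focus-focus singularities}
\sss \label{sss:model} Let $n\geq2$ and
$$V=\Spec K[u,v,z^{\pm1},w_1^{\pm1},\ldots,w_{n-2}^{\pm1}]/(uv-1-z).$$
On $V^{\an}$ we consider the functions
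$$\zeta=\val z,\qquad \omega=(\val w_j)_j,\qquad \alpha=\min(0,\zeta)-\val v.$$
We have $\alpha\leq\val u$, with equality unless $\val(1+z)>0$, in which case $\zeta=0$. For a continuous function $\delta\colon\R^{n-2}\to\R$, we define a proper continuous map
$$\pi_\delta=(a,\zeta,\omega)\colon V^{\an}\to\R^n,\qquad a=\max\{\alpha,\min\{\delta(\omega),\val u\}\}.$$
For $n=2$ this is the local model of \cite[\S8]{KoSo}. The function $\delta$ records the position of the singular locus $\Delta_\delta=\{\zeta=0,\ a=\delta(\omega)\}$.

\begin{lemma}\label{lem:model}
The map $\pi_\delta$ is an affinoid torus fibration over $\R^n\setminus\Delta_\delta$. The monodromy of the integral affine structure around $\Delta_\delta$ is $(a,\zeta,\omega)\mapsto(a\pm\zeta,\zeta,\omega)$. The fiber over a point $(a,0,\omega)$ of $\Delta_\delta$ is the affinoid domain
$$\{\val u\geq a,\ \val v\geq-a,\ \val z=0,\ \val w=\omega\}.$$
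\end{lemma}
\begin{proof}
The open subsets $\{u\neq0\}$ and $\{v\neq0\}$ of $V$ are tori, with coordinates $(u,z,w)$ and $(v,z,w)$. Over the complement of $\{\zeta=0,\,a\geq\delta(\omega)\}$, the map $\pi_\delta$ is the tropicalization $(\val u,\zeta,\omega)$ of the first torus. Over the complement of $\{\zeta=0,\,a\leq\delta(\omega)\}$, it is $(\alpha,\zeta,\omega)$, the tropicalization of the second torus followed by a homeomorphism. The two charts are related by $\val v=-\val u$ for $\zeta>0$ and by $\val v=\zeta-\val u$ for $\zeta<0$. This gives the monodromy. The last assertion follows from the definition of $a$.
\end{proof}

\begin{definition}
Let $\rho$ be a continuous map from a $K$-analytic space to a topological space $B$. A point $b\in B$ is {\em smooth} if $\rho$ is an affinoid torus fibration over a neighbourhood of $b$. It is a {\em focus-focus point} if the restriction of $\rho$ over some open neighbourhood of $b$ is isomorphic to the restriction of some $\pi_\delta$ over an open subset of $\R^n$, with $b$ corresponding to a point of $\Delta_\delta$.
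\end{definition}
As usual, an isomorphism consists of a $K$-analytic isomorphism of the total spaces and a compatible homeomorphism of the bases.

\section{Linearization along strata}
\sss Let $\fW$ be a regular formal $k$-scheme with a strict normal crossings divisor $G_0+\cdots+G_s+H$, where the $G_j$ are prime. Assume that the reduction $W$ of $\fW$ is a $k$-variety and equals $G_0\cap\cdots\cap G_s$. We set $L_j=\cO(-G_j)|_W$ and $L^m=\bigotimes_jL_j^{m_j}$ for $m\in\N^{s+1}$. The normal bundle of $W$ is
$$\bN=\Spec_W\bigoplus_{m\in\N^{s+1}}L^m.$$
It carries a strict normal crossings divisor whose components correspond to those on $\fW$. Let $\fN$ be its completion along the zero section. A function $f$ on $\fW$ whose divisor is supported on $\sum G_j+H$ has an initial form $f_0$, which is a section of some $L^m$, and thus a function on $\bN$. The next result is a logarithmic form of Grauert's linearization argument \cite{Gra}.

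\begin{prop}\label{prop:linear}
Let $U\subset W$ be an open subset such that
$$H^1(U,L^m)=H^1(U,T_W(-\log H)\otimes L^m)=0\quad\text{for all }m\neq0.$$
Then there is an isomorphism $\fN|_U\to\fW|_U$ that is the identity on $U$ and matches the divisors. If $f$ is as above and has multiplicity one along $G_0$, we can arrange that $f$ pulls back to $f_0$.
\end{prop}
\begin{proof}
Call a local isomorphism $\fN\to\fW$ {\em admissible} if it matches the divisors and induces the identity on the graded algebra $\bigoplus L^m$ of the ideal of $W$. Admissible isomorphisms exist locally on $W$. To see this, choose equations $x_j$ for the $G_j$, and functions that restrict to \'etale coordinates on $W$ and include equations for the local components of $H$. They define an \'etale morphism from $\fW$ to $\mathbb A^{\dim W}\times\Spf k[[x_0,\ldots,x_s]]$. Their initial forms do the same for $\fN$. The two morphisms have the same reduction, so they are isomorphic.

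The admissible isomorphisms therefore form a torsor under the sheaf $\mathcal G$ of admissible automorphisms of $\fN$. The logarithm identifies $\mathcal G$ with the sheaf $\prod_{m\neq0}\mathcal A\otimes L^m$ of logarithmic derivations of positive degree, where
$$0\to\cO_W^{s+1}\to\mathcal A\to T_W(-\log H)\to0$$
is the Atiyah extension. Thus $\mathcal G$ is complete for a central filtration with quotients $\bigoplus_{|m|=d}\mathcal A\otimes L^m$, $d\geq1$. These have no $H^1$ on $U$, so that we obtain a section of the torsor over $U$ by successive approximation.

The resulting isomorphism pulls $f$ back to $hf_0$, where $h$ is a unit that equals $1$ on $U$. Consider the automorphism of $\fN|_U$ that multiplies local sections of $L_0$ by $h$ and fixes $\cO_U$ and the other $L_j$. It takes $f_0$ to $hf_0$, and it suffices to compose with its inverse.
\end{proof}

\sss Our induction will pass through formal schemes that need not come from a model of $X$. We set $r=n-2$.

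\begin{definition}
A {\em Looijenga germ} is a regular flat formal $R$-scheme $\fY$, formally of finite type, such that
$$\mathrm{div}(t)=E_0+\cdots+E_r+\sum_iN_iF_i$$
has strict normal crossings, the reduction of $\fY$ is $S=E_0\cap\cdots\cap E_r$, and the curves $C_i=F_i\cap S$ are the boundary components of a Looijenga pair $(S,D)$. Its {\em charge} is $Q(S,D)$.
\end{definition}

\sss Let $\fY$ be a Looijenga germ, and set $L_j=\cO(-E_j)|_S$. Let $B$ be the union of the open faces of the dual complex that correspond to strata contained in $S$. It consists of an open $r$-simplex $\tau$ corresponding to $S$, an open $(n-1)$-simplex for each $C_i$, and an open $n$-simplex for each node of $D$. The valuations $\xi_j>0$ and $\eta_i\geq0$ of local equations for $E_j$ and $F_i$ give coordinates on these simplices, subject to $\sum\xi_j+\sum N_i\eta_i=1$. They define a retraction $\rho_{\fY}\colon\fY_\eta\to B$, where $B$ is embedded in $\fY_\eta$ by monomial valuations. We give $B$ the path metric defined by these coordinates, and we put
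$$\mu=\min_j\xi_j,\qquad\Theta_\varepsilon=\Big\{\sum_i\eta_i\leq\varepsilon\mu\Big\}\subset B\qquad(\varepsilon>0).$$

\begin{definition}\label{def:mod}
An {\em $\varepsilon$-modification} of $\rho_{\fY}$ is a continuous retraction $\rho\colon\fY_\eta\to B$ such that:
\begin{enumerate}
\item $\rho$ maps $\rho_{\fY}^{-1}(\Theta_\varepsilon)$ into $\Theta_\varepsilon$ and agrees with $\rho_{\fY}$ elsewhere;
\item \label{it:bound} $\dist(\rho,\rho_{\fY})\leq c\,(\mu\circ\rho_{\fY})$ for some constant $c$.
\end{enumerate}
\end{definition}

\sss \label{sss:blowup} We can blow up $\fY$ at a curve $C_i$ or at a node of $D$, and complete along the strict transform of $S$. The result $\fY_1$ is a Looijenga germ of the same charge. Blowing up $C_i$ leaves $(S,D)$ unchanged, replaces every $L_j$ by $L_j(C_i)$, and replaces $\xi_j$ by $\xi_j-\eta_i$. Blowing up a node of $C_i\cap C_l$ blows up $S$ at that node, and replaces $\xi_j$ by $\xi_j-\min(\eta_i,\eta_l)$ on the corresponding simplex.

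In both cases, the base of $\fY_1$ is a subdivision of the open neighbourhood $B_1\subset B$ of $\tau$ where the new functions $\xi_j$ are positive, and $\rho_{\fY_1}$ is the restriction of $\rho_{\fY}$ over $B_1$. The set $\Theta_{\varepsilon/2}$ for $\fY_1$ is closed in $B$ and contained in $\Theta_\varepsilon$. Hence every $\varepsilon/2$-modification of $\rho_{\fY_1}$ extends, by $\rho_{\fY}$, to an $\varepsilon$-modification of $\rho_{\fY}$.

For completions of models, the following statement is contained in \cite{NXY,MPS}.

\begin{lemma}\label{lem:toric}
Every point of $B\setminus\tau$ is smooth for $\rho_{\fY}$. If $\fY$ has charge zero, then so is every point of $\tau$.
\end{lemma}
\begin{proof}
Let $W$ be a node, a curve $C_i$, or, in charge zero, the surface $S$. By blow-ups as in \eqref{sss:blowup} that do not affect a neighbourhood of the open face of $W$, we can arrange that $W$ with its boundary is a toric pair and that the summands of its conormal bundle are nef. For $W=C_i$, we blow up nodes on $C_i$. For $W=S$, we use \eqref{sss:looijenga} and the fact that the toric boundary supports an ample divisor.

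The logarithmic tangent bundle of $W$ is then trivial, and nef line bundles on $W$ have no $H^1$. By Proposition \ref{prop:linear}, the completion of $\fY$ along $W$ is that of a toric variety along an orbit closure, with $t$ a primitive character. Thus $\rho_{\fY}$ is a tropicalization map over the open star of the face of $W$.
\end{proof}

\section{Splitting off a focus-focus locus}
\begin{prop}\label{prop:split}
Let $\fY$ be a Looijenga germ of charge $Q$, and let $\varepsilon>0$. There exist an $\varepsilon$-modification $\rho$ of $\rho_{\fY}$ and disjoint closed subsets $\Delta_1,\ldots,\Delta_Q$ of $\Theta_\varepsilon$ with the following properties. The points of the $\Delta_l$ are focus-focus points, and all other points of $B$ are smooth. Each $\Delta_l$ is the image of $\tau$ under a piecewise affine embedding that extends by the identity to the boundary of $\tau$.
\end{prop}
\begin{proof}
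We use induction on $Q$. The case $Q=0$ is Lemma \ref{lem:toric}, so we assume $Q>0$. By \eqref{sss:blowup} and Lemma \ref{lem:toric}, we are free to blow up boundary strata.

\medskip\noindent{\em Step 1: linearization.} By \eqref{sss:looijenga}, we may assume that there is a morphism of Looijenga pairs $\pi\colon(S,D)\to(S',D')$ that blows up a smooth point $p$ of $D'$. Let $E$ be the exceptional curve, $C'$ the component of $D'$ through $p$, and $C$ its strict transform. After blowing up more nodes, $D$ has at least three components and $(C')^2<0$. Then $C'$ can be contracted to a point of a projective surface \cite{Ar}. Let $U'\subset S'$ and $U\subset S$ be the inverse images of an affine neighbourhood of that point. The surface $U$ is projective over an affine surface, with $C\cup E$ as its only positive-dimensional fiber. In particular, coherent sheaves on $U$ have no $H^2$.

Let $C_+$ be a component of $D$ adjacent to $C$. For $M$ large, $A=C+MC_+$ is positive on $C$ and on $E$, and hence ample on $U$. Put $\mathcal F=\cO_S\oplus T_S(-\log D)$. Choose $q>0$ such that $H^1(U,\mathcal F(qA))=0$ and such that $\cO(qA)$ and all the $L_j(qA)$ are globally generated on $U$. By \eqref{sss:blowup}, we may replace every $L_j$ by $L_j(2qA)$. For $m\neq0$, the sheaf $\mathcal F\otimes L^m$ is then a quotient of a direct sum of copies of $\mathcal F(qA)$ on $U$, so that its $H^1$ vanishes. Proposition \ref{prop:linear} gives an isomorphism of formal $R$-schemes
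$$\fY|_U\cong\fN|_U,$$
which we fix. Here $\fN$ is the completed normal bundle of $S$, on which $t$ acts through its initial form $t_0$. The integers $b_j=(L_j\cdot E)$ are positive. Since $\mathrm{div}(t)$ has degree zero on $E$, their sum is the multiplicity $N$ of the divisor $F_i$ that cuts out $C$.

\medskip\noindent{\em Step 2: a germ of smaller charge.} There are line bundles $L'_j$ on $S'$ with $L_j=(\pi^*L'_j)(-b_jE)$. The section $t_0$ on $S\setminus E=S'\setminus\{p\}$ extends to a section $t'_0$ of $L'_0\otimes\cdots\otimes L'_r$, with divisor $\sum N_i\pi(C_i)$. We form $\bN'=\Spec_{S'}\bigoplus(L')^m$ and its completion $\fN'$ along the zero section, with $t=t'_0$. Gluing $\fN'|_{U'}$ to $\fY|_{S\setminus E}$ along $U\setminus E$, we obtain a Looijenga germ $\fY'$ of charge $Q-1$ with reduction $S'$. It has the same dual complex and the same multiplicities as $\fY$, so that its base is again $B$.

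\medskip\noindent{\em Step 3: coordinates.} The conormal bundle of $C'\cong\PP^1$ in $S'$ has positive degree. By Proposition \ref{prop:linear}, the completion of $(S',D')$ along $C'$ is that of a toric pair, namely the total space of a line bundle on $\PP^1$. The powers of the conormal bundle have no $H^1$, so that line bundles on this completion are determined by their degree on $C'$. We can therefore identify the $L'_j$ with toric line bundles. After rescaling one of these identifications by a unit, $t'_0$ is an invariant section.

Thus $\bN'$ is formally toric along $C'$. We choose characters $z,u,x'_0,\ldots,x'_r$ as follows: $z$ is a coordinate on $C'$, scaled so that $z(p)=-1$; $u$ is an equation for $C'$ in $S'$ away from the nodes; $x'_j$ generates $L'_j$ away from the nodes; and $t=u^Nx'_0\cdots x'_r$. We put
$$v=(1+z)/u,\qquad w_j=u^{b_j}x'_j,\qquad\text{so that }t=w_0\cdots w_r.$$
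The completion of $\bN$ along $C\cup E$ is obtained from these toric data by blowing up the ideal $(u,1+z)$ in the surface and twisting the line bundles by $-b_jE$. The complement of the boundary in the blown-up toric surface is $\{uv=1+z\}$, and there $w_j$ generates $L_j$. This identifies $\tube{C\cup E}$ with an open subset of $V^{\an}$. We use the notation of \eqref{sss:model}, except that we view $\omega=(\val w_0,\ldots,\val w_r)$ as a point of the hyperplane $\{\sum\omega_j=1\}\cong\R^r$, which contains $\tau$.

Let $\sigma\subset B$ be the open face of $C$, and let $O$ be its open star. For $a\geq0$ and $\omega_j>b_ja$, let $\iota(a,\omega)$ be the point of $\sigma\cup\tau$ with $\xi_j=\omega_j-b_ja$. Its $\eta$-coordinate along $C$ is $a$. Away from $C$, the divisors $E_j$ have equations $w_j$ along $E$. At the point $C\cap E$ they have equations $w_jv^{b_j}$, and the divisor through $C$ has equation $1/v$. It follows that
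\begin{equation}\label{eq:tubeE}
\begin{gathered}
\tube{E}=\{\val u>0,\ \val(1+z)>0,\ \omega_j>b_j\max(0,\alpha)\text{ for all }j\},\\
\rho_{\fY}=\iota(\max(0,\alpha),\omega)\ \text{ on }\tube{E}.
\end{gathered}
\end{equation}
In the same way, in $\fY'_\eta$ we have
\begin{equation}\label{eq:tubep}
\begin{gathered}
\tube{p}=\{\val u>0,\ \val(1+z)>0,\ \omega_j>b_j\val u\text{ for all }j\},\\
\rho_{\fY'}=\iota(\val u,\omega)\ \text{ on }\tube{p}.
\end{gathered}
\end{equation}
Finally, if we remove the strict transform of $\{z=-1\}$ from the blown-up toric surface, we again get the total space of a line bundle on $\PP^1$, with zero section $C$ and fiber coordinate $1/v$. Hence $\bN$ is formally toric along $C$, for the torus $\{v\neq0\}$. The functions $(\alpha,\zeta,\omega)$ therefore identify $O$ with an open subset of $\R^n$, in such a way that $\iota(a,\omega)=(a,0,\omega)$, $\sigma=O\cap\{\zeta=0\}$, and
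\begin{equation}\label{eq:tubeC}
\tube{C}=\{v\neq0,\ (\alpha,\zeta,\omega)\in O\},\qquad\rho_{\fY}=(\alpha,\zeta,\omega)\ \text{ on }\tube{C}.
\end{equation}

\medskip\noindent{\em Step 4: moving the singularity.} Choose a rational number $\kappa>0$ with $N\kappa<1$ and $\kappa/(1-N\kappa)\leq\varepsilon$. Put $\delta(\omega)=\kappa\max(0,\min_j\omega_j)$. The strip
$$\Sigma=\{\iota(a,\omega)\mid\omega\in\tau,\ 0\leq a\leq\delta(\omega)\}$$
is closed in $B$. On it we have $\delta(\omega)\leq\varepsilon\mu$, so that $\Sigma\subset\Theta_\varepsilon$. We define $\rho_\delta\colon\fY_\eta\to B$ by $\rho_\delta=\rho_{\fY}$ outside $\tube{E}$, and by
$$\rho_\delta=\iota(a,\omega),\qquad a=\max\{\alpha,\min\{\delta(\omega),\val u\}\},$$
on $\tube{E}$. By \eqref{eq:tubeE}, the maps $\rho_\delta$ and $\rho_{\fY}$ differ only at points of $\tube{E}$ with $\alpha<\delta(\omega)$. At such a point both take values in $\Sigma$, and
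$$0\leq a-\max(0,\alpha)\leq\min\{\delta(\omega),\val u,\val(1+z)\}.$$
The ideal $\mathcal I_E$ of $E$ in $\fY$ satisfies $\val\mathcal I_E=\min\{\mu\circ\rho_{\fY},\val u,\val(1+z)\}$ on $\tube{E}$. Thus
$$\dist(\rho_\delta,\rho_{\fY})\leq c\,\val\mathcal I_E$$
for some constant $c$. The right hand side is continuous and vanishes outside the open set $\tube{E}$. So $\rho_\delta$ is continuous. The points of $B$ specialize to generic points of strata, which do not lie on $E$. It follows that $\rho_\delta$ is an $\varepsilon$-modification of $\rho_{\fY}$. Its restriction over $B\setminus\Sigma$ is that of $\rho_{\fY}$, and is an affinoid torus fibration by Lemma \ref{lem:toric}.

We claim that $\rho_\delta$ and $\pi_\delta$ have the same restriction over $O$. We have $\rho_\delta^{-1}(O)=\tube{C\cup E}$. The two maps agree on $\tube{E}$ by definition. They agree on $\tube{C\setminus E}$ by \eqref{eq:tubeC}, because $\alpha=\val u$ there. Conversely, let $x\in V^{\an}$ be a point with $\pi_\delta(x)=(a,\zeta,\omega)\in O$. If $a=\alpha$, then $x\in\tube{C}$ by \eqref{eq:tubeC}. Otherwise $\alpha<a\leq\val u$, so that $\val(1+z)>0$ and $\pi_\delta(x)\in\sigma$. Then $a>0$ and $\omega_j>b_ja$, and $x\in\tube{E}$ by \eqref{eq:tubeE}. This proves the claim. Hence
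$$\Delta_Q=\{\iota(\delta(\omega),\omega)\mid\omega\in\tau\}$$
consists of focus-focus points of $\rho_\delta$, and the other points of $B\setminus\tau$ are smooth.

\medskip\noindent{\em Step 5: comparison with $\fY'$.} Let
$$B'=B\setminus\{\iota(a,\omega)\mid a\geq\delta(\omega)\},$$
an open neighbourhood of $\tau$. We claim that the restrictions of $\rho_\delta$ and $\rho_{\fY'}$ over $B'$ are isomorphic.

The variety $\bN'\setminus\{t=0\}$ is the open subset of $\bN\setminus\{t=0\}$ lying over $S\setminus E$. This open immersion realizes $\tube{U'}$ and $\tube{U}$ as analytic domains in the same $K$-analytic space. It induces the given identification over $U\setminus E$, and on $\tube{p}$ it is the inclusion of \eqref{eq:tubep} in \eqref{eq:tubeE}. Together with the identity over $S\setminus E$, it defines a morphism $j\colon\fY'_\eta\to\fY_\eta$. Over $S\setminus E$ we have $\rho_\delta\circ j=\rho_{\fY'}$. A point of $\tube{E}$ lies in $\rho_\delta^{-1}(B')$ if and only if $\val u<\delta(\omega)$. By \eqref{eq:tubep}, these are exactly the points of $\tube{p}$ that lie in $\rho_{\fY'}^{-1}(B')$, and on them both maps equal $\iota(\val u,\omega)$. Therefore $j$ restricts to a morphism $\rho_{\fY'}^{-1}(B')\to\rho_\delta^{-1}(B')$ over $B'$. It is an isomorphism, because it is one over each member of the open cover $\{U,S\setminus E\}$ of $\fY$.

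Now choose $0<\varepsilon'<\kappa$, so that $\Theta_{\varepsilon'}\subset B'\cap\Theta_\varepsilon$. By induction, $\rho_{\fY'}$ has an $\varepsilon'$-modification $\rho'$ with focus-focus loci $\Delta_1,\ldots,\Delta_{Q-1}$. We let $\rho$ be $\rho'$ over $B'$ and $\rho_\delta$ over $B\setminus\Theta_{\varepsilon'}$. These maps agree on the overlap. Condition \eqref{it:bound} of Definition \ref{def:mod} holds because $\mu\circ\rho_\delta\leq\mu\circ\rho_{\fY}$. Thus $\rho$ has all the required properties.
\end{proof}

\section{The discriminant of the SYZ fibration}
\sss Let $X$ be a maximally degenerate Calabi-Yau variety with a minimal model $\cX$. Let $S$ be a two-dimensional stratum along which $\cX$ is snc, and let $D_S$ be the union of the smaller strata in $S$. Then $(S,D_S)$ is a Looijenga pair. Indeed, $K_S+D_S\sim0$ by adjunction. Every stratum contains a zero-dimensional stratum, since $\Sk(X)$ has pure dimension $n$. So $D_S$ is a non-empty union of cycles of rational curves, and it is connected by \cite[4.37]{Kol}. The surface $S$ is birationally ruled, and the base of the ruling is rational because it is dominated by a component of $D_S$. Thus the completion of $\cX$ along $S$ is a Looijenga germ. We write $\tau_S$ for the open face of $\Sk(X)$ corresponding to $S$.

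\begin{theorem}\label{thm:main}
Let $X$ be a maximally degenerate Calabi-Yau variety over $K$ of dimension $n\geq2$. Assume that $X$ has a minimal model $\cX$ that is snc along all its two-dimensional strata, for instance a Kulikov model. Let $Z$ be the union of the faces of $\Sk(X)$ of codimension $\geq3$. Then there exist a continuous retraction
$$\rho\colon X^{\an}\to\Sk(X)$$
and finitely many disjoint open piecewise affine cells $\Delta_l\subset\Sk(X)\setminus Z$ of dimension $n-2$, with boundary in $Z$, such that:
\begin{enumerate}
\item $\rho$ is an affinoid torus fibration over the complement of $Z\cup\bigcup_l\Delta_l$;
\item every point of every $\Delta_l$ is a focus-focus point;
\item each two-dimensional stratum $S$ contributes exactly $Q(S,D_S)$ of the cells, and these have the same boundary as $\tau_S$.
\end{enumerate}
We can arrange that $\rho$ and $\rho_{\cX}$ agree over the complement of any given neighbourhood of the faces of codimension $\geq2$.
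\end{theorem}
\begin{proof}
Fix a small $0<\varepsilon<1$. For every two-dimensional stratum $S$, let $B_S$ be the open star of $\tau_S$. The restriction of $\rho_{\cX}$ over $B_S$ is the retraction attached to the completion of $\cX$ along $S$. We apply Proposition \ref{prop:split} to this germ, and obtain an $\varepsilon$-modification supported over a subset $\Theta_\varepsilon(S)$ of $B_S$.

At a point of $\Theta_\varepsilon(S)$, the barycentric coordinates of the vertices of $\tau_S$ are strictly larger than all the others. Hence the sets $\Theta_\varepsilon(S)$ are disjoint. Each of them is closed in $\Sk(X)\setminus Z$. We define $\rho$ by the chosen modification over $\Theta_\varepsilon(S)$, and by $\rho_{\cX}$ elsewhere. This is a retraction, and it is continuous on the open set $\rho_{\cX}^{-1}(\Sk(X)\setminus Z)$. On $\Theta_\varepsilon(S)$, the function $\mu$ tends to zero as we approach $Z$. Thus condition \eqref{it:bound} of Definition \ref{def:mod} shows that $\rho$ is also continuous at the points of $\rho_{\cX}^{-1}(Z)$. The remaining assertions follow from Proposition \ref{prop:split} near the sets $\Theta_\varepsilon(S)$, and from \eqref{sss:models} at all other points outside $Z$.
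\end{proof}

\sss The proof also determines the monodromy. Each cell $\Delta_l$ comes from an exceptional curve $E$ in a toric model of some $(S,D_S)$, and lies in the wall $\sigma$ of the boundary curve that meets $E$. By Lemma \ref{lem:model}, the monodromy around $\Delta_l$ is the primitive transvection that fixes $\sigma$ and has direction $\partial\iota/\partial a$. The coordinates $(-b_0,\ldots,-b_r,1)$ of this vector are the intersection numbers of $E$ with the components of the special fiber of the germ at that stage of the induction.

\section{Threefolds without a focus-focus fibration}
\sss We will now show that the conclusion of Theorem \ref{thm:main} can fail. The obstruction is an \'etale cover whose deck transformation has fixed points on the skeleton. Similar phenomena occur for Enriques and bielliptic surfaces \cite{Mo} and for quotients of abelian varieties \cite{GO}. Our point is that the obstruction applies to every retraction, and survives all small deformations.

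\sss \label{sss:example} Let $P=(\PP^1)^4$, with the involution
$$g(z_1,z_2,z_3,z_4)=(z_1^{-1},z_2^{-1},-z_3,-z_4),$$
which has sixteen fixed points. Consider a $g$-invariant Laurent polynomial
$$f=1-\sum_{m\in\{-1,0,1\}^4\setminus\{0\}}c_mz^m,\qquad c_m\in tk[t].$$
It defines a divisor $Y\subset P_K$ of type $(2,2,2,2)$. We assume that $Y$ is smooth and avoids the fixed points. This holds for general $f$, because the invariant sections $(z_1+z_1^{-1})^{e_1}(z_2+z_2^{-1})^{e_2}z_3^{\pm1}z_4^{\pm1}$ with $e_1,e_2\in\{0,1\}$ have no common zero. The residue $\Omega$ of $f^{-1}\bigwedge_idz_i/z_i$ is a $g$-invariant volume form on $Y$. So $X=Y/\langle g\rangle$ is a Calabi-Yau threefold with geometric fundamental group $\Z/2$. We write $q\colon Y\to X$ for the quotient map.

Since $H^1(P,T_P)=H^2(P,\Omega_P^3)=0$, we have $H^1(Y,T_P|_Y)=0$. Thus all first order deformations of $Y$ come from changing $f$. Taking $g$-invariants, we see that our threefolds $X$ are Zariski dense in a complete family.

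\sss \label{sss:weight} We will use the weight function $\wt_\Omega$ of \cite{MuNi}, whose minimum locus is the essential skeleton. We normalize it to vanish at a reduced component of a model on which $\Omega$ generates the relative canonical sheaf. Then $\wt_\Omega=-\ln\|\Omega\|$ for Temkin's K\"ahler seminorm \cite[\S8]{Te}. In particular, it is local for the analytic topology. As the residue characteristic is zero, it is compatible with \'etale morphisms and algebraic base change. For the invariant form on a split torus, it is non-negative and vanishes exactly at the Gauss points of the fibers of the tropicalization.

Let $\KK$ be the completed algebraic closure of $K$.

\begin{lemma}\label{lem:fixed}
The minimum of $\wt_\Omega$ on $Y_{\KK}^{\an}$ is zero. There are points $y\in Y_{\KK}^{\an}$, with infinitely many distinct values of $(\val z_3,\val z_4)$, such that:
\begin{enumerate}
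\item $y$ has weight zero and value group $\Q$, and $g(y)=y$;
\item $y$ is a limit of points of weight zero and value group $\Q$ that are not fixed by $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The closure $\cY$ of $Y$ in $P_R$ is defined over a curve, and its special fiber is the toric boundary of $P_k$. By inversion of adjunction \cite[4.9]{Kol}, the pair $(\cY,\cY_k)$ is log canonical. Since $\Omega$ generates $\omega_{\cY/R}$, we get $\wt_\Omega\geq0$.

Write $m=(m',m'')\in\Z^2\times\Z^2$. The polygon
$$\{\lambda\in\R^2\mid\val c_m+\langle m'',\lambda\rangle\geq0\text{ for all }m\}$$
contains $0$ in its interior, and it is bounded because $Y$ avoids the fixed points. Let $\lambda$ be a rational point in the interior of an edge. The exponents $m$ for which equality holds at $\lambda$ all have the same $m''$, since the nonzero vectors of $\{-1,0,1\}^2$ are primitive. Complete $z^{(0,m'')}$ to a basis of the monomials in $z_3,z_4$, and rescale the two basis elements by constants to get coordinates $s,w$ of valuation zero at $\lambda$. On the affinoid torus over $(0,0,\lambda)$, the polynomial $f$ reduces to $1-sh(z_1,z_2)$ with $h\neq0$. So the part of $Y_{\KK}^{\an}$ over $(0,0,\lambda)$ has smooth irreducible reduction, isomorphic to $\{h\neq0\}\subset\Gm^3$. Its Shilov point $y$ is fixed by $g$, because $g$ preserves this affinoid domain.

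The map $(z_1,z_2,w)$ to $\Gm^3$ is \'etale at $y$, sends $y$ to the Gauss point over $0$, and induces an isomorphism of completed residue fields. It is therefore an isomorphism near $y$ \cite[3.4.1]{Be93}. We have
$$\Omega=\pm\Big(s\frac{\partial f}{\partial s}\Big)^{-1}\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}\wedge\frac{dw}{w},$$
and $|1+s\,\partial f/\partial s|<1$ near $y$. Hence $y$ and the points corresponding to nearby Gauss points have weight zero. Those with $\val z_1\neq0$ are not fixed by $g$, and we can choose them with rational coordinates.
\end{proof}

\begin{theorem}\label{thm:counter}
Let $X$ be as in \eqref{sss:example}, and let $K'$ be a finite extension of $K$. Then $\Sk(X_{K'})$ has dimension three. For every continuous retraction $\rho\colon X_{K'}^{\an}\to\Sk(X_{K'})$, infinitely many points of $\Sk(X_{K'})$ are neither smooth nor focus-focus.
\end{theorem}
\begin{proof}
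The proof of Lemma \ref{lem:fixed} shows that the skeleton has dimension three. Let $y$ be a point as in that lemma, and let $b\in\Sk(X_{K'})$ be its image. We obtain infinitely many points $b$ in this way, since $z_3^2$ and $z_4^2$ are rational functions on $X$. Suppose that $b$ is smooth or focus-focus. Then, over a neighbourhood $U$ of $b$, we can identify $\rho$ with a tropicalization map or with some $\pi_\delta$. In both cases we use the torus coordinates $(u,z,w)$.

We first show that the inclusion $U\to\rho^{-1}(U)$ is the section given by the Gauss points of the torus $\{u\neq0\}$. Let $b'\in U$ be a point outside the wall $\{\zeta=0\}$. On the affinoid torus $\rho^{-1}(b')$, the form $\Omega$ is the invariant form times a unit, and this unit has constant absolute value. The point $b'$ lies in this fiber and minimizes the weight, so it is the Gauss point by \eqref{sss:weight}. Such points $b'$ are dense in $U$, and both sections are continuous. Hence they agree.

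In particular, the coordinates of $b$ in $\R^3$ are rational. So $F=\rho^{-1}(b)\widehat\otimes_{K'}\KK$ is the generic fiber of a smooth affine formal scheme. By Lemma \ref{lem:model}, its special fiber $\widetilde F$ is either $\Gm^3$ or $(\mathbb A^2\setminus\{uv=1\})\times\Gm$. We have
$$H^1_{\text{\'et}}(F,\mu_2)=H^1_{\text{\'et}}(\widetilde F,\mu_2)$$
by \cite[\S5]{Be94}. The Picard group of $\widetilde F$ is trivial. Its units are, up to constants, the monomials in $u,z,w$ in the first case and the monomials in $z,w$ in the second. Thus the restriction of the double cover $q$ to $F$ is obtained by extracting a square root of such a monomial $\chi$. The \'etale cohomology of $F$ is the direct limit of that of its open neighbourhoods \cite[\S4.3]{Be93}, and $\rho$ is proper. After shrinking $U$, the same description of $q$ therefore holds over all of $\rho^{-1}(U)\widehat\otimes_{K'}\KK$.

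By Lemma \ref{lem:fixed}, there is a point $y'$ of weight zero and value group $\Q$ that lies over $U$ and is not fixed by $g$. Then $q$ splits at $q(y')$. This is a Gauss point with rational coordinates, so its residue field is $k(u,z,w)$ after rescaling the variables. It follows that all exponents of $\chi$ are even. Hence $q$ splits over $F$. This is impossible, because $q(y)$ lies in $F$ and has only one preimage.
\end{proof}

\begin{cor}\label{cor:kulikov}
Let $X$ be as in \eqref{sss:example}. For every finite extension $K'$ of $K$ over which $X$ has a semistable snc-model, $X_{K'}$ is maximally degenerate, and no minimal model of $X_{K'}$ is snc along all its two-dimensional strata. In particular, $X$ has no Kulikov model over any finite extension of $K$.
\end{cor}
\begin{proof}
The first assertion follows from Theorem \ref{thm:counter}. If such a minimal model existed, Theorem \ref{thm:main} would give a retraction for which every point other than the finitely many vertices is smooth or focus-focus. This contradicts Theorem \ref{thm:counter}. A Kulikov model is both a semistable snc-model and a minimal model of this kind.
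\end{proof}

\end{document}
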